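\documentclass[11pt]{article}

\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\NN}{\mathbb{N}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\tp}{\operatorname{tp}}
\newcommand{\St}{\operatorname{St}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\e}{\varepsilon}

\begin{document}

\title{Elementary equivalence preserves neither\\ finite presentability nor property (T)}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $G$ be a finitely generated group isomorphic to a proper direct factor of itself. We show that $G$ lies in a Cantor set of marked groups, all elementarily equivalent to $G$. As an application, we obtain a finitely presented group that is elementarily equivalent to $2^{\aleph_0}$ pairwise non-quasi-isometric finitely generated groups. We also construct a group $G$ with Kazhdan's property (T) that is elementarily equivalent to $G\times\ZZ$. Thus, even among finitely generated groups, the first-order theory determines neither finite presentability nor property (T).
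\end{abstract}

\section{Introduction}

Two groups $G$ and $H$ are \emph{elementarily equivalent}, written $G\equiv H$, if they satisfy the same first-order sentences. Every infinite group is elementarily equivalent to an uncountable one, so questions about finiteness or rigidity properties become interesting only when both groups are required to be finitely generated. This leads to the following notion (see, e.g., \cite{KMO}).

\begin{defn}
The \emph{first-order genus} of a finitely generated group $G$ is the class of all finitely generated groups $H$ such that $H\equiv G$, considered up to isomorphism.
\end{defn}

In the classical cases, members of the same genus resemble each other closely. Finitely generated nilpotent groups $G$ and $H$ are elementarily equivalent if and only if $G\times\ZZ\cong H\times \ZZ$ \cite{Oge91}. The genus of a non-uniform higher rank arithmetic group consists of that group alone \cite{ALM}. The genus of a hyperbolic group consists of hyperbolic groups \cite{Sel,And}; in particular, it is countable and all its members are finitely presented.

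Uncountable genera do exist. Thomas observed that this follows from the non-smoothness of the isomorphism relation on the space $\G$ of finitely generated marked groups \cite{TV}; see the discussion in \cite{Osi21}. Osin \cite{Osi21} called a group $G$ \emph{condensed} if its isomorphism class in $\G$ has no isolated points, and proved that the closure of this class then contains $2^{\aleph_0}$ elementarily equivalent, non-isomorphic groups. In \cite{Osi23}, he constructed finitely presented condensed groups. However, the large genus provided by \cite{Osi21} is that of a Baire generic point of the closure, and the argument gives no information about the genus of $G$ itself, or of any other group chosen in advance. In particular, it does not tell us whether a finitely presented group can have uncountable genus.

The purpose of this paper is to show that it can, and that property (T) is also invisible to first-order logic. We start with a general result, which replaces the generic point by a prescribed one.

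\begin{thm}\label{main}
Let $G$ be a finitely generated group such that $G\cong G\times A$ for some non-trivial group $A$. Then there is an injective, continuous map $f\colon 2^{\NN}\to\G$ with the following properties.
\begin{enumerate}
\item[(a)] For every $W\subseteq \NN$, the group $f(W)$ is a quotient of $G$ and $f(W)\equiv G$.
\item[(b)] If $W$ is finite, then $f(W)\cong G$.
\item[(c)] If $W$ is infinite, then $f(W)$ is not finitely presented.
\end{enumerate}
\end{thm}

Nothing needs to be known about the theories of $G$ and $A$; the proof is a back-and-forth argument in the spirit of Feferman and Vaught \cite{FV}. Finitely generated groups satisfying the hypothesis go back to Jones \cite{Jon} and Meier \cite{Mei}. Examples with property (T) were recently obtained in \cite{Long} from elementary matrix groups over rings that split in the same way. In Section \ref{SecFP} we construct a finitely presented ring of this kind and derive the following.

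\begin{thm}\label{FP}
There exists a finitely presented group with property {\rm (T)} whose first-order genus contains $2^{\aleph_0}$ pairwise non-quasi-isometric groups. In particular, neither finite presentability nor recursive presentability is preserved by elementary equivalence of finitely generated groups.
\end{thm}

All the groups produced in the proof of Theorem \ref{FP} have property (T), being quotients of a single Kazhdan group. Our last result uses a different mechanism.

\begin{thm}\label{T}
There exists a finitely generated group $G$ with property {\rm (T)} such that $G\equiv G\times\ZZ$. In particular, none of the following is preserved by elementary equivalence of finitely generated groups: property {\rm (T)}, Serre's property {\rm FA}, and finiteness of the abelianization.
\end{thm}

Here $G$ is a central extension of a group acting on a CAT$(-1)$ complex with cells of larger and larger area. An equation of bounded length cannot detect the central element associated with a large cell, and this forces a part of the center to split off in an ultrapower of $G$. The idea of splitting off central factors in ultrapowers appears in the work of Oger on cancellation \cite{Oge83}. Property (T) is obtained from an expander graph, as in \cite{Zuk,OW}.

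We are not aware of an earlier pair of elementarily equivalent, finitely generated groups of which exactly one is finitely presented, or exactly one has property (T).

\section{Marked groups and first-order logic}

We first fix notation and recall a few standard facts. An \emph{$n$-generated marked group} is a group together with a generating $n$-tuple, up to isomorphisms respecting the tuples. Equivalently, it is a normal subgroup of the free group $F_n$. The product topology on $2^{F_n}$ makes the set $\G_n$ of such objects a compact metrizable space, and $\G$ is the increasing union of the spaces $\G_n$. A map to $\G_n$ is continuous if and only if, for every $w\in F_n$, the set of points at which $w$ represents the identity is clopen.

For the material below, see \cite{Hod}. We regard groups as structures with the single ternary relation $xy=z$; this does not affect elementary equivalence. Given an $n$-tuple $\bar a$ in a group $A$ and an integer $r\ge 0$, the \emph{$r$-type} $\tp_r(\bar a)$ is the set of all formulas $\varphi(x_1,\ldots,x_n)$ of quantifier rank at most $r$ satisfied by $\bar a$. For fixed $n$ and $r$, there are finitely many $r$-types, and each of them is defined by one formula. It follows that
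\begin{equation}\label{ext}
\tp_{r+1}(\bar a)=\tp_{r+1}(\bar a')\quad\Longrightarrow\quad \forall\, b\in A\;\;\exists\, b'\in A\quad \tp_r(\bar a,b)=\tp_r(\bar a',b').
\end{equation}

\begin{lem}[Fra\"iss\'e]\label{EF}
Let $G$ and $H$ be groups. Suppose that for every $r\ge 0$ we have a relation $\sim_r$ between tuples in $G$ and tuples of the same length in $H$, such that the following hold.
\begin{enumerate}
\item[(a)] The empty tuples are related by $\sim_r$ for all $r$.
\item[(b)] If $\bar u\sim_0\bar v$, then $\bar u$ and $\bar v$ satisfy the same atomic formulas.
\item[(c)] If $\bar u\sim_{r+1}\bar v$, then for every $u\in G$ there is $v\in H$ such that $(\bar u,u)\sim_r(\bar v,v)$, and vice versa.
\end{enumerate}
Then $G\equiv H$.
\end{lem}

We will also use three classical results. Every group is elementarily equivalent to its ultrapowers. If $G_1\equiv H_1$ and $G_2\equiv H_2$, then $G_1\times G_2\equiv H_1\times H_2$ \cite{FV}. Finally, an ultraproduct of abelian groups with respect to a non-principal ultrafilter on $\NN$ is algebraically compact \cite{Ekl}; that is, it is a direct summand of every abelian group containing it as a pure subgroup.

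\section{Proof of Theorem \ref{main}}

Let $G\cong G\times A$ be as in the theorem. Iterating the decomposition, we obtain subgroups $A_m\cong A$ and $B_m\cong G$ such that
\begin{equation}\label{dec}
G=A_1\times\cdots\times A_m\times B_m,\qquad B_m=A_{m+1}\times B_{m+1}
\end{equation}
for all $m\in\NN=\{1,2,\ldots\}$. We identify each $A_m$ with $A$ and denote by $\pi_m\colon G\to A$ the projection onto $A_m$. It is trivial on $A_l$ for $l\ne m$. Let $N=\bigoplus_{m\in\NN}A_m\lhd G$. For $I\subseteq\NN$, let
$$
G_I=G\Big/\bigoplus_{m\notin I}A_m .
$$
The natural homomorphism $G_I\to G/N\times\prod_{m\in I}A$ is injective. Thus an element $u\in G_I$ is determined by its image in $G/N$ and its \emph{coordinates} $u(m)\in A$, $m\in I$. We record two properties of this description.
\begin{enumerate}
\item[(i)] If $g\in G$ and $u\in G_I$ have the same image in $G/N$, then $u(m)=\pi_m(g)$ for all but finitely many $m\in I$.
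\item[(ii)] Finitely many coordinates of an element of $G_I$ can be changed arbitrarily without changing the other coordinates or the image in $G/N$.
\end{enumerate}

For a tuple $\bar g$ in $G$ and a formula $\varphi$, let
$$
D(\varphi,\bar g)=\{m\in\NN\mid A\models\varphi(\pi_m(\bar g))\}.
$$
We call $I\subseteq\NN$ \emph{thick} if $I\cap D(\varphi,\bar g)$ is infinite whenever $D(\varphi,\bar g)$ is infinite. In particular, thick sets are infinite, and $\NN$ is thick.

\begin{lem}\label{thick}
If $I$ and $J$ are thick, then $G_I\equiv G_J$.
\end{lem}

\begin{proof}
For tuples $\bar u$ in $G_I$ and $\bar v$ in $G_J$, write $\bar u\sim_r\bar v$ if they have the same image in $G/N$ and there is a bijection $\theta\colon I\to J$ such that
\begin{equation}\label{theta}
\tp_r(\bar u(m))=\tp_r(\bar v(\theta(m)))\qquad\forall\, m\in I.
\end{equation}
The second condition says that every $r$-type occurs the same number of times, finite or infinite, among the coordinates of $\bar u$ and of $\bar v$. We verify the assumptions of Lemma \ref{EF}. Condition (a) holds since $I$ and $J$ are infinite. Condition (b) holds since an atomic formula is true in $G_I$ if and only if it is true in $G/N$ and in every coordinate.

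By symmetry, it remains to prove one half of (c). Suppose that $\bar u\sim_{r+1}\bar v$, as witnessed by $\theta$, and let $u\in G_I$. Choose a lift $(\bar g,g)$ of $(\bar u,u)$ to $G$, and let $v_0$ be the image of $g$ in $G_J$. Call an $r$-type \emph{frequent} if it equals $\tp_r(\pi_m(\bar g,g))$ for infinitely many $m\in\NN$. By (i) and thickness, each frequent type occurs infinitely often among the coordinates of $(\bar u,u)$, and also among those of $(\bar v,v_0)$. Since there are only finitely many $r$-types, all but finitely many coordinates of either tuple have frequent types.

Let $F$ be the finite set of all $m\in I$ such that the $m$th coordinate of $(\bar u,u)$ or the $\theta(m)$th coordinate of $(\bar v,v_0)$ has a non-frequent type. By (\ref{ext}) and (ii), we can change the coordinates of $v_0$ in $\theta(F)$ to get an element $v\in G_J$ such that
$$
\tp_r(\bar u(m),u(m))=\tp_r(\bar v(\theta(m)),v(\theta(m)))\qquad\forall\, m\in F.
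$$
The tuples $(\bar u,u)$ and $(\bar v,v)$ have the same image in $G/N$. Each frequent type still occurs infinitely often in both of them. Non-frequent types occur only in $F$ and $\theta(F)$, respectively, where they are matched by $\theta$. Therefore, $(\bar u,u)\sim_r(\bar v,v)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
There are countably many sets $D(\varphi,\bar g)$. Let $D_1,D_2,\ldots$ list the infinite ones, each appearing infinitely often. Choose natural numbers
$$
k_1<m_1<k_2<m_2<\cdots
$$
with $k_i\in D_i$ for all $i$. For $W\subseteq\NN$, let $I(W)=\NN\setminus\{m_i\mid i\in W\}$. This set contains all the $k_i$ and hence is thick. Fix a generating tuple of $G$, and let $f(W)$ be the group $G_{I(W)}$ marked by the image of this tuple. Lemma \ref{thick} gives $f(W)\equiv G_\NN=G$, which proves (a).

An element $g\in G$ becomes trivial in $f(W)$ if and only if $g\in N$ and its finite support is contained in $\{m_i\mid i\in W\}$. This is a clopen condition on $W$, so $f$ is continuous. Since $A\ne 1$, the map $f$ is injective.

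If $W$ is finite, then (\ref{dec}) shows that $f(W)\cong A^k\times G\cong G$ for some $k\ge 0$. If $W$ is infinite, then the kernel of $G\to f(W)$ is the union of a strictly increasing sequence of normal subgroups of $G$. Hence it is not the normal closure of a finite set. As $G$ is finitely generated, $f(W)$ is not finitely presented.
\end{proof}

\section{Constructing finitely presented groups of uncountable genus}\label{SecFP}

To apply Theorem \ref{main}, we need a finitely presented group isomorphic to a proper direct factor of itself. We first construct a ring with this property and then pass to a Steinberg group. The passage from rings to Kazhdan groups follows \cite{CK,Long}. All rings are associative and unital.

Let $R$ be the ring with generators
$$
a_i,\;\; a_i^*,\;\; b_i,\;\; b_i^*,\;\; z_i\quad (1\le i\le 3),\qquad d_{ij}=d_{ji}\quad(1\le i<j\le 3)
$$
and the relations below. The \emph{support} of a generator is the set of its indices, and $i\ne j$ range over $\{1,2,3\}$.
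\begin{enumerate}
\item[(R1)] Generators with disjoint supports commute.
\item[(R2)] $a_i^*a_i=b_i^*b_i=1$, \ $a_i^*b_i=b_i^*a_i=0$, \ $a_ia_i^*+b_ib_i^*=1$.
\item[(R3)] $d_{ij}=a_ia_j\,a_i^*a_j^*+b_ib_j\,d_{ij}\,b_i^*b_j^*$.
\item[(R4)] $z_i^2=z_i$, \ $z_id_{ij}=d_{ij}z_i=d_{ij}z_j$, \ $z_iz_jd_{ij}=z_iz_j$.
\end{enumerate}
The relations (R2) are those of the Leavitt algebra. Informally, each $z_i$ is a diagonal matrix whose entries form one and the same sequence of orthogonal central idempotents, and $d_{ij}$ serves to compare two copies of this sequence.

Let $S=R/(z_1,z_2,z_3)$. This ring is non-zero. Indeed, consider the free abelian group with basis $\NN^3$. Let $a_i$ and $b_i$ act on the $i$th coordinate by $n\mapsto 2n-1$ and $n\mapsto 2n$, and let $a_i^*$ and $b_i^*$ be their transposes. Let $d_{ij}$ be the projection onto the span of the triples whose $i$th and $j$th coordinates have the same $2$-adic valuation. Together with $z_i=0$, these operators satisfy (R1)--(R4).

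\begin{lem}\label{ring}
We have $R\cong S\times R$.
\end{lem}

\begin{proof}
Let $R'$ be obtained from $R$ by adjoining a central element $e$ subject to $e^2=e$ and $ez_i=0$ for all $i$. Then $R'=R'e\times R'(1-e)\cong S\times R$, so it suffices to show that $R\cong R'$.

For fixed $i\ne j$, we abbreviate $a=a_ia_j$, $a^*=a_i^*a_j^*$, $b=b_ib_j$, $b^*=b_i^*b_j^*$, and $d=d_{ij}$. Then $d=aa^*+bdb^*$, and (R1)--(R3) give
\begin{equation}\label{d}
da=a,\quad a^*d=a^*,\quad db=bd,\quad b^*d=db^*,\quad da_ib_j=0,\quad a_j^*da_j=a_ia_i^*.
\end{equation}

We first construct a homomorphism $\Psi\colon R'\to R$. In $R$, put $e_i=a_i^*z_ia_i$ and $z_i'=b_i^*z_ib_i$. The element $z_i$ commutes with $d$, $a_j$, and $a_j^*$. By the last identity in (\ref{d}), it commutes with $a_ia_i^*$, and hence with $b_ib_i^*$. It follows that $e_i$ and $z_i'$ are idempotents and
\begin{equation}\label{z}
z_i=a_ie_ia_i^*+b_iz_i'b_i^*.
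\end{equation}
Multiplying $dz_i=dz_j$ by $a^*$ on the left and by $a$ on the right, we get $e_i=e_j$. Thus $e_1=e_2=e_3$. The support of any generator omits some index $k$, and then this generator commutes with $e_k$ by (R1). Hence $e_1$ is central in $R$.

Multiplying the last two groups of relations in (R4) by $b^*$ on the left and by $b$ on the right, we obtain
$$
z_i'd=dz_i'=dz_j',\qquad z_i'z_j'd=z_i'z_j'.
$$
Multiplying $z_iz_jd=z_iz_j$ by $a_i^*b_j^*$ on the left and by $a_ib_j$ on the right, we obtain $e_iz_j'=0$. Finally, (R1) remains valid with $z_i'$ in place of $z_i$, since $z_i'$ is a product of generators with support $\{i\}$. Therefore, there is a homomorphism $\Psi\colon R'\to R$ that sends $e$ to $e_1$, sends $z_i$ to $z_i'$, and fixes the other generators.

Conversely, in $R'$, put $z_i''=ea_ia_i^*+b_iz_ib_i^*$. These elements are idempotents and satisfy (R1), as $e$ is central. Using (R2), (R3), and $ez_i=0$, we compute
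\begin{gather*}
dz_i''=e\,aa^*+b\,(dz_i)\,b^*,\qquad z_i''d=e\,aa^*+b\,(z_id)\,b^*,\\
z_i''z_j''=e\,aa^*+b\,(z_iz_j)\,b^*,\qquad z_i''z_j''d=e\,aa^*+b\,(z_iz_jd)\,b^*.
\end{gather*}
So the $z_i''$ satisfy (R4), and there is a homomorphism $\Phi\colon R\to R'$ that sends $z_i$ to $z_i''$ and fixes the other generators. We have $\Psi\Phi(z_i)=z_i$ by (\ref{z}), while $\Phi\Psi(e)=a_1^*z_1''a_1=e$ and $\Phi\Psi(z_i)=b_i^*z_i''b_i=z_i$. Thus $\Phi$ and $\Psi$ are mutually inverse.
\end{proof}

For a ring $U$, the \emph{Steinberg group} $\St_5(U)$ is generated by symbols $x_{ij}(u)$, where $1\le i\ne j\le 5$ and $u\in U$, subject to the relations $x_{ij}(u)x_{ij}(u')=x_{ij}(u+u')$ and
$$
[x_{ij}(u),x_{kl}(u')]=\begin{cases} x_{il}(uu')&\text{if } j=k,\ i\ne l,\\ 1&\text{if } j\ne k,\ i\ne l.\end{cases}
$$
It maps onto the group generated by the elementary $5\times 5$ matrices, so it is non-trivial if $U\ne0$. If the ring $U$ is finitely presented, then $\St_5(U)$ is finitely presented by a theorem of Krsti\'c and McCool \cite{KM}. If $U$ is finitely generated, then $\St_5(U)$ has property (T) by a theorem of Ershov and Jaikin-Zapirain \cite{EJ}. The next fact is well known.

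\begin{lem}\label{St}
For any rings $U$ and $V$, we have $\St_5(U\times V)\cong\St_5(U)\times\St_5(V)$.
\end{lem}

\begin{proof}
The maps $x_{ij}(u)\mapsto x_{ij}(u,0)$ and $x_{ij}(v)\mapsto x_{ij}(0,v)$ define homomorphisms from $\St_5(U)$ and $\St_5(V)$ to $\St_5(U\times V)$. By the defining relations, $x_{ij}(u,0)$ commutes with $x_{kl}(0,v)$ whenever $(k,l)\ne(j,i)$. Hence it also commutes with $x_{ji}(0,v)=[x_{jk}(0,v),x_{ki}(0,1)]$, where $k\ne i,j$. We obtain a homomorphism $\St_5(U)\times\St_5(V)\to\St_5(U\times V)$, which is inverse to the one induced by the two projections.
\end{proof}

\begin{proof}[Proof of Theorem \ref{FP}]
The group $G=\St_5(R)$ is finitely presented and has property (T). By Lemmas \ref{ring} and \ref{St}, we have $G\cong G\times\St_5(S)$, and $\St_5(S)\neq 1$. Let $f$ be the map given by Theorem \ref{main}. Its image is a Cantor set of marked groups elementarily equivalent to $G$. The points $f(W)$ with $W$ finite are finitely presented and dense in this set. By \cite[Corollary 1.2]{MOW}, every non-empty perfect subset of $\G$ with a dense subset of finitely presented groups meets $2^{\aleph_0}$ quasi-isometry classes. This proves the first claim. The second follows since there are only countably many finitely generated, recursively presented groups.
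\end{proof}

\begin{rem}
Since $f(\{i\})\to f(\emptyset)$ as $i\to\infty$, the group $G$ is condensed. Thus, in contrast to \cite{Osi23}, we know that this finitely presented condensed group itself belongs to an uncountable elementary equivalence class in the closure of its isomorphism class.
\end{rem}

\section{Constructing a Kazhdan group $G$ such that $G\equiv G\times\ZZ$}

We begin with a criterion for a group to absorb $\ZZ$ up to elementary equivalence. For integers $k,q\ge0$, let
$$
w_{k,q}=[x_1,y_1]\cdots[x_k,y_k]\,z^q .
$$
As usual, an integer is divisible by $0$ only if it equals $0$.

\begin{prop}\label{absorb}
Let $G$ be a group with a central subgroup $C=\bigoplus_{m\in\NN}\ZZ$. Suppose that for all $k,q\ge0$ there is $M$ with the following property: if $(c_m)_{m\in\NN}\in C$ is a value of the word $w_{k,q}$ in $G$, then $q$ divides $c_m$ for all $m\ge M$. Then $G\equiv G\times\ZZ$.
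\end{prop}

\begin{proof}
Fix a non-principal ultrafilter on $\NN$, and let $G^*$ be the corresponding ultrapower of $G$. Let $C_n\le C$ be the sum of the summands with indices $m\ge n$, and let $D\le G^*$ be the ultraproduct of the subgroups $C_n$. Then $D$ is central in $G^*$.

Let $G^*_{ab}$ be the abelianization of $G^*$, written additively. Suppose that the image of $d=(d_n)\in D$ belongs to $qG^*_{ab}$ for some $q\ge0$. Then $d$ is a value of $w_{k,q}$ in $G^*$ for some $k$. Hence $d_n$ is a value of $w_{k,q}$ in $G$ for almost all $n$ with respect to the ultrafilter. If moreover $n\ge M$, the assumption gives $d_n\in qC_n$. Therefore, $d\in qD$.

Taking $q=0$, we see that $D$ embeds in $G^*_{ab}$; taking $q\ge1$, we see that the embedding is pure. Since $D$ is algebraically compact, there is a retraction $G^*\to D$. As $D$ is central, $G^*=L\times D$, where $L$ is the kernel of the retraction. Finally, $D$ is isomorphic to an ultrapower of $C$, so $D\equiv C\cong C\times\ZZ\equiv D\times\ZZ$. Consequently,
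$$
G\equiv L\times D\equiv L\times D\times\ZZ\equiv G\times\ZZ. \qedhere
$$
\end{proof}

Our group will be defined by a graphical presentation over a free product. Let $P=L_1*L_2$. A \emph{labelled graph} is a bipartite graph $\Theta$ with vertices of types $1$ and $2$, in which each edge $e$ carries two labels $\ell_1(e)\in L_1$ and $\ell_2(e)\in L_2$. A \emph{corner of type $i$} is an ordered pair $(e,e')$ of distinct edges with a common vertex of type $i$; its label is $\ell_i(e)^{-1}\ell_i(e')$. A \emph{gallery} is a sequence of edges in which every two consecutive edges form a corner, and its label is the product of the labels of these corners. A gallery is \emph{closed} if its first and last edges coincide. We assume that the components of $\Theta$ are finite and that the following conditions hold.
\begin{enumerate}
\item[(C1)] The girth of $\Theta$ is at least $8$.
\item[(C2)] For $i=1,2$, the labels of the corners of type $i$ are non-trivial and pairwise distinct.
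\end{enumerate}

Let $K\lhd P$ be the normal closure of the labels of all closed galleries, and let $Q=P/K$. Let $T$ be the Bass--Serre tree of $P$, and let $\e$ be the edge of $T$ whose endpoints $v_1$, $v_2$ are stabilized by $L_1$, $L_2$. We use the same notation for their images in the graph $\Lambda=T/K$, on which $Q$ acts.

Choose a base edge in each component $\Omega$ of $\Theta$. For an edge $e$ of $\Omega$, let $g_e\in Q$ be the image of the label of a gallery from the base edge to $e$; it does not depend on the gallery. The rule $e\mapsto g_e\e$ defines a graph map $\iota_\Omega\colon\Omega\to\Lambda$. For every component $\Omega$ and every $g\in Q$, we attach to $\Lambda$ a cone over $\Omega$ along $g\iota_\Omega$. The result is a triangle complex $X$, and $Q$ acts on it, permuting the cones and the triangles freely. We give each triangle the metric of the hyperbolic triangle with angle $\pi/4$ at the apex of the cone and angles $\pi/3$ at the other two vertices. Its area is $\pi/12$.

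\begin{lem}\label{CAT}
The complex $X$ is a {\rm CAT}$(-1)$ space.
\end{lem}

\begin{proof}
Let $Y$ be the complex obtained from the single edge $\e$ by attaching the cone over each component of $\Theta$ along the type-preserving map, and metrized as above. Assign the group $L_i$ to $v_i$ and the trivial group to all other cells. For the flag formed by the triangle over $e$, the edge $\e$, and the vertex $v_i$, use the twisting element given by $\ell_i(e)$; all other twisting elements are trivial. This defines a complex of groups over $Y$. By the van Kampen theorem, its fundamental group is $Q$.

Consider the links in the local developments. The link of an apex is a component of $\Theta$ with edges of length $\pi/4$. The link of $v_i$ is a bipartite graph with edges of length $\pi/3$. Its vertices are the elements of $L_i$ and the pairs $(h,v)$, where $h\in L_i$ and $v$ is a vertex of $\Theta$ of type $i$; the pair $(h,v)$ is joined to $h\ell_i(e)$ for each edge $e$ at $v$. There are no circuits of length $2$, since corner labels are non-trivial. A circuit of length $4$ would give distinct pairs $(h,v)$, $(h',v')$ and corners $(e_1,e_2)$ at $v$ and $(e_1',e_2')$ at $v'$ such that
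$$
h\ell_i(e_1)=h'\ell_i(e_1'),\qquad h\ell_i(e_2)=h'\ell_i(e_2').
$$
The two corners then have the same label, so they coincide by (C2). This forces $(h,v)=(h',v')$, a contradiction. Together with (C1), this shows that every circuit in every link has length at least $2\pi$.

A complex of groups with finitely many shapes of cells and curvature at most $-1$ is developable \cite[Theorem III.$\mathcal C$.4.17]{BH}. Thus $L_1$ and $L_2$ embed in $Q$, and the vertex links of $X$ are exactly the graphs just described. Moreover, $K$ acts freely on $T$, so $\pi_1(\Lambda)=K$. This group is generated by conjugates of labels of closed galleries, and the corresponding loops are coned off in $X$. Hence $X$ is simply connected. A simply connected, piecewise hyperbolic $2$-complex with finitely many shapes that satisfies the link condition is CAT$(-1)$ \cite[Chapter II.5]{BH}.
\end{proof}

We now specify the data. Let $p=101$ and $E=\FF_p\times\FF_p\times\FF_p^3$. Let $E^0\le E$ be the subgroup of elements with zero first coordinate. For $i=1,2$, let $L_i=E_i\times\langle t_i\rangle$, where $E_i$ is a copy of $E$ and $t_i$ has infinite order. The graph $\Theta$ is the disjoint union of three parts.

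\medskip
\noindent\emph{(1) An expander $\Omega_0$.} This is the incidence graph of the points of $\FF_p^3$ and the affine lines with directions $(1,s,s^2)$, $s\in\FF_p$ (cf. \cite{Wen}). It is $p$-regular and has $p^3$ vertices of each type. Any three distinct directions are linearly independent, so its girth is at least $8$.

Consider the operator that averages a function on points first over lines and then back over points. It multiplies the character associated with $\zeta=(\zeta_0,\zeta_1,\zeta_2)\ne0$ by the proportion of $s\in\FF_p$ with $\zeta_0+\zeta_1s+\zeta_2s^2=0$, which is at most $2/p$. Hence the normalized adjacency operator between the two types of vertices has norm at most
$$
\lambda=\sqrt{2/p}<0.15
$$
on functions with mean zero. In particular, $\Omega_0$ is connected.

For each $i$, we identify the set of vertices of type $i$ with $\FF_p^3$ in an arbitrary way. At such a vertex $v$, we give the $p$ incident edges the labels $(x,x^2,xv)\in E_i$, $x\in\FF_p$. The corner labels are $(x'-x,\,x'^2-x^2,\,(x'-x)v)$ with $x\ne x'$. Since $p$ is odd, each element of $E_i\setminus E_i^0$ is the label of exactly one corner of type $i$ in $\Omega_0$.

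\medskip
\noindent\emph{(2) Two cycles of length $8$.} On an oriented cycle, the labels of the positively oriented corners can be prescribed arbitrarily; the other corners then carry the inverse labels. On the first cycle we use $t_1$ once, and on the second we use $t_2$ once. For each $i$, seven positively oriented corners of type $i$ remain, and we label them by the elements $(0,j,0)\in E_i^0$, $1\le j\le 7$.

\medskip
\noindent\emph{(3) Long cycles.} For each $m\in\NN$, we take an oriented cycle $\Omega_m$ of length $8m$. We label the positively oriented corners of type $i$ by powers $t_i^j$ with $j\ge2$, never using the same exponent twice. Let $r_m\in K$ be the label of the gallery that goes once around $\Omega_m$ from its base edge.

\medskip
Conditions (C1) and (C2) hold by construction, so Lemma \ref{CAT} applies. Each cone over $\Omega_m$ is a disc of area $2\pi m/3$. The following lemma is a form of the familiar area estimate for straightened surfaces.

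\begin{lem}\label{area}
For every $m\in\NN$, there is a homomorphism $\delta_m\colon K\to\ZZ$, invariant under conjugation by $P$, with the following properties.
\begin{enumerate}
\item[(a)] We have $\delta_m(r_m)=1$, and $\delta_m$ vanishes on the labels of closed galleries in all components other than $\Omega_m$.
\item[(b)] If $w\in K$ is a value of $w_{k,q}$ in $P$ and $m>2(4k+q)$, then $q$ divides $\delta_m(w)$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\Delta$ be the union of the open triangles in the cone attached along $\iota_{\Omega_m}$, and let $y\in\Delta$. The orbit $Qy$ is closed and discrete in $X$. Since $X$ is contractible, excision gives
$$
H_1(X\setminus Qy)\cong H_2(X,X\setminus Qy)\cong\bigoplus_{g\in Q}\ZZ,
$$
where the summands are oriented using the orientation of $\Omega_m$. Summing the coordinates, we obtain a $Q$-invariant homomorphism $\deg_y\colon H_1(X\setminus Qy)\to\ZZ$.

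For $u\in P$, let $\gamma(u)$ be the image in $\Lambda$ of the path from $v_1$ to $uv_1$ in $T$. As $1$-chains, these paths satisfy $\gamma(uu')=\gamma(u)+u\gamma(u')$. If $w\in K$, then $\gamma(w)$ is a cycle and $\gamma(uwu^{-1})=u\gamma(w)$. Thus $\delta_m(w)=\deg_y\gamma(w)$ defines a $P$-invariant homomorphism $K\to\ZZ$.

If $w$ is the label of a closed gallery in a component $\Omega$, then $\gamma(w)$ is a translate of the image under $\iota_\Omega$ of the corresponding cycle of $\Omega$. It bounds in a cone over $\Omega$. This cone misses $Qy$ if $\Omega\ne\Omega_m$, and contains exactly one point of $Qy$ if $\Omega=\Omega_m$. This proves (a). The labels of closed galleries normally generate $K$, so (a) determines $\delta_m$. In particular, $\delta_m$ does not depend on the choice of $y\in\Delta$.

To prove (b), write $w=u_1\cdots u_n$, where $n=4k+q$ and the $u_j\in P$ are the values of the successive letters of $w_{k,q}$. We may assume that $n\ge1$. For $u\in P$, let $\sigma(u)$ be the geodesic from $v_1$ to $uv_1$ in $X$, and let $\eta(u)$ be the cycle $\gamma(u)-\sigma(u)$. Put $h_j=u_1\cdots u_{j-1}$. Since $w\in K$, the paths $h_j\sigma(u_j)$ form a closed geodesic polygon $\Pi$ with $n$ sides.

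By Reshetnyak's majorization theorem \cite{Res}, there is a $1$-Lipschitz map from a (possibly degenerate) convex polygon with at most $n$ sides in the hyperbolic plane to $X$ whose restriction to the boundary parametrizes $\Pi$. Its image $Z$ is compact and has $2$-dimensional Hausdorff measure at most $\pi n$. The translates of $\Delta$ are pairwise disjoint. Therefore, the set of all $y\in\Delta$ such that $Qy\cap Z\ne\emptyset$ has area at most $\pi n$. The area of $\Delta$ is $2\pi m/3>\pi n$, so we can choose $y$ such that $Qy$ misses $Z$.

For this choice, $\Pi$ is null-homotopic in $X\setminus Qy$, and all the cycles $\eta(u_j)$ avoid $Qy$. In $H_1(X\setminus Qy)$, we have
$$
\gamma(w)=\Pi+\sum_{j=1}^nh_j\eta(u_j)=\sum_{j=1}^nh_j\eta(u_j).
$$
Hence $\delta_m(w)=\sum_j\deg_y\eta(u_j)$. The cycle $\eta(u^{-1})$ is a translate of $\eta(u)$ with the opposite orientation, so the terms coming from the commutators cancel. What remains is a sum of $q$ equal integers.
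\end{proof}

By part (a), the maps $\delta_m$ combine into an epimorphism $\delta\colon K\to\bigoplus_{m\in\NN}\ZZ$, which is invariant under conjugation by $P$. We define
$$
G=P/\ker\delta .
$$
Then $C=K/\ker\delta\cong\bigoplus_{m\in\NN}\ZZ$ is a central subgroup of $G$. The labels of closed galleries in parts (1) and (2) of $\Theta$ are trivial in $G$. The two cycles in part (2) express $t_1$ and $t_2$ in terms of $E_1$ and $E_2$, so $G$ is generated by the images of these two finite groups.

\begin{lem}\label{Kazhdan}
The group $G$ has property {\rm (T)}.
\end{lem}

\begin{proof}
By the Delorme--Guichardet theorem \cite[Theorem 2.12.4]{BHV}, it suffices to show that every affine isometric action of $G$ on a real Hilbert space $\mathcal H$ has a fixed point. Let $\mathcal H_i$ be the fixed set of $E_i$. It is a non-empty closed affine subspace, and we need to show that $\mathcal H_1\cap\mathcal H_2\ne\emptyset$. We claim that
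\begin{equation}\label{angle}
\|y_1-y_2\|^2\ge\tfrac45\left(d(y_2,\mathcal H_1)^2+d(y_1,\mathcal H_2)^2\right)\qquad\forall\, y_1\in\mathcal H_1,\; y_2\in\mathcal H_2 .
\end{equation}

Since the labels of closed galleries in $\Omega_0$ are trivial in $G$, the elements $g_e$ are well defined in $G$ for all edges $e$ of $\Omega_0$. Send the endpoint of type $i$ of $e$ to $g_ey_i$. As $y_i$ is fixed by $E_i$, this gives a well-defined map $\varphi$ from the vertex set of $\Omega_0$ to $\mathcal H$. The endpoints of every edge are sent to points at distance $\|y_1-y_2\|$. Let $\Var_i$ be the variance of $\varphi$ on the set of vertices of type $i$, with respect to the uniform measure. Averaging the squared length over all edges and using the bound $\lambda$, we get
\begin{equation}\label{var}
\|y_1-y_2\|^2\ge\Var_1+\Var_2-2\lambda\sqrt{\Var_1\Var_2}\ge(1-\lambda)(\Var_1+\Var_2).
\end{equation}

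To estimate $\Var_2$, we take the barycenter of the orbit $E_1y_2$ as the origin. Then $E_1$ acts linearly, $\sum_{c\in E_1}cy_2=0$, and $\|y_2\|=d(y_2,\mathcal H_1)$. Let $v$ be a vertex of type $1$. The images of its neighbors are obtained from the points $\ell_1(e)y_2$, where $e$ ranges over the edges at $v$, by applying a single isometry. Their variance is therefore
$$
\|y_2\|^2-\Big\|\frac1p\sum_{e\ni v}\ell_1(e)y_2\Big\|^2 .
$$
Each element of $E_1\setminus E_1^0$ labels exactly one corner. Hence the average over $v$ of the subtracted term equals
$$
\frac1{p^5}\Big(p^4\|y_2\|^2+\sum_{c\in E_1\setminus E_1^0}\langle cy_2,y_2\rangle\Big)
=\frac{\|y_2\|^2}{p}-\frac1{p^5}\sum_{c\in E_1^0}\langle cy_2,y_2\rangle\le\frac{\|y_2\|^2}{p}.
$$
The last inequality holds because averaging over $E_1^0$ is an orthogonal projection. By regularity of $\Omega_0$, the number $\Var_2$ is at least the average of these local variances. Thus $\Var_2\ge(1-1/p)\,d(y_2,\mathcal H_1)^2$. By symmetry, $\Var_1\ge(1-1/p)\,d(y_1,\mathcal H_2)^2$. Since $(1-\lambda)(1-1/p)>4/5$, inequality (\ref{angle}) follows from (\ref{var}).

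If $y_1$ is the projection of $y_2$ to $\mathcal H_1$, then (\ref{angle}) gives $d(y_1,\mathcal H_2)\le\frac12\|y_1-y_2\|$. The same holds with the indices interchanged. Projecting alternately to $\mathcal H_1$ and $\mathcal H_2$, we obtain a Cauchy sequence, whose limit lies in $\mathcal H_1\cap\mathcal H_2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T}]
The group $G$ is finitely generated and has property (T) by Lemma \ref{Kazhdan}. Suppose that $c=(c_m)\in C$ is a value of $w_{k,q}$ in $G$. Lifting the values of the variables to $P$, we obtain a value $w\in K$ of $w_{k,q}$ such that $\delta(w)=c$. By Lemma \ref{area}, $q$ divides $c_m$ for all $m>2(4k+q)$. Proposition \ref{absorb} now gives $G\equiv G\times\ZZ$. Property (T) implies property FA and finiteness of the abelianization \cite{BHV}, whereas $G\times\ZZ$ maps onto $\ZZ$ and has none of the three properties.
\end{proof}

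\begin{rem}
The construction above uses infinitely many relations, and we do not know whether the group in Theorem \ref{T} can be chosen finitely presented. Our methods also leave open whether amenability is preserved by elementary equivalence of finitely generated groups.
\end{rem}

\end{document}
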